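# Density of hyperbolicity in unimodal families of arbitrary real critical order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that hyperbolic parameters are dense in the family $a-|x|^\ell$ for every real $\ell>1$. The same holds for every family $t f$, where $f=1-|\Phi|^\ell$ is concave and $\Phi$ is a $C^3$ diffeomorphism with nonpositive Schwarzian derivative. For these families we also prove combinatorial rigidity, a closing lemma with a Hölder bound, positive transversality, monotonicity of entropy, and monotonicity of the Lyapunov exponents of repelling cycles. The proofs use only real variables.

## 1. Introduction

### Background

How does the dynamics of a unimodal map change when its maximum is raised, and what do the sets of constant kneading sequence look like? For skew tent maps these sets are curves (Misiurewicz–Visinescu [MV]). Buczolich and Keszthelyi [BK] showed that the curves are $C^1$ and that their slopes determine the Lyapunov exponent. Those maps are uniformly expanding. For maps with a critical point, the best previous results are the following.

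* **Density of hyperbolicity** was proved for the quadratic family by Graczyk–Świątek [GS] and Lyubich [Ly]. Kozlovski, Shen and van Strien [KSS] proved it for real polynomials, including $a-|x|^\ell$ for even integers $\ell$. Rempe-Gillen and van Strien [RS] treated certain entire families. These proofs rest on quasiconformal rigidity.
* **Monotonicity of entropy** for even $\ell$ is due to Sullivan, Milnor–Thurston [MT] and Douady–Hubbard. Tsujii [Ts] derived it from positive transversality.
* Levin, Shen and van Strien [LSS] proved positive transversality for many locally holomorphic families. For general real exponents they need $\ell$ to be large in terms of a bound on the combinatorics. They note that no purely real method had succeeded for any $\ell>1$.
* A 2026 preprint of Benedicks and Rodrigues [BR] states monotonicity of the kneading sequence and entropy of $a-|x|^\ell$ for all $\ell>1$. It uses Teichmüller theory for a dense set of exponents, followed by continuity. We do not use it.

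To our knowledge, density of hyperbolicity in $a-|x|^\ell$ was not known for any $\ell$ other than the even integers, and no real proof was known even for $\ell=2$.

### Results

Write $Sh=h'''/h'-\frac32(h''/h')^2$. For real $\ell>1$, let $\mathcal C_\ell$ be the class of **concave** maps
$$f=1-|\Phi|^\ell:[0,1]\to[0,1],$$
where $\Phi:[0,1]\to[-1,1]$ is a $C^3$ diffeomorphism with $S\Phi\le0$. Put $c=\Phi^{-1}(0)$ and $f_t=tf$ for $0<t\le1$.

A parameter is *hyperbolic* if $f_t$ has a cycle with multiplier of modulus less than $1$. For maps with negative Schwarzian derivative this is the usual notion [MS]. A parameter is *superstable* if $c$ is periodic. In all four theorems, $f\in\mathcal C_\ell$.

**Theorem A (density and rigidity).** The hyperbolic parameters are open and dense in $(0,1]$. If all cycles of $f_t$ are repelling, then no other parameter has the same kneading sequence as $t$.

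**Theorem B (closing lemma).** There is $\gamma>0$, depending only on $\ell$, with the following property. If $w<t=f_t(c)$ and the $f_t$-orbit of $w$ contains $c$, then there is a superstable parameter $t_*<t$ with
$$t^\gamma-t_*^\gamma\le4\,(t-w)^\gamma .$$

**Theorem C (positive transversality).** If $c$ has minimal period $n$ under $f_t$, then
$$\frac{\partial_t f_t^n(c)}{Df_t^{\,n-1}(f_t(c))}>0 .$$
The kneading sequence is monotone in $t$, and the topological entropy is nondecreasing.

**Theorem D (Lyapunov exponents of cycles).** Along any cycle of minimal period $q$ with multiplier $\lambda\notin[0,1]$,
$$\frac{d}{dt}\Big(\frac1q\log|\lambda|\Big)\ge\frac1t .$$

**Examples.**

1. For $\Phi(w)=2w-1$, the map $f_t$ is affinely conjugate to $a-|x|^\ell$ with $a=(2t-1)(2t)^{1/(\ell-1)}$. So **hyperbolic parameters of $a-|x|^\ell$ are dense in $[0,2^{1/(\ell-1)}]$ for every real $\ell>1$.**
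2. The map $\sin\pi w$ belongs to $\mathcal C_2$.
3. Let $\Phi$ be the Möbius map sending $0,\alpha,1$ to $-1,0,1$, where $\frac1{\ell+1}\le\alpha\le\frac{\ell}{\ell+1}$. Then $f\in\mathcal C_\ell$, and $f_t$ has turning point $(\alpha,t)$. This is an analogue of the skew tent family of [BK] with a critical point.

Theorems A and B are the main new results. Theorems C and D are new in this generality, apart from the monotonicity statement of [BR] for Example 1.

### Method

Transversality concerns the sum of the weights $1/Df_t^j$ along an orbit [Ts]. We order the orbit by position, starting from the critical value, and prove that **every partial sum is positive**. The proof is a summation by parts against a monotone coboundary of a first return map. A quantitative version gives Theorem B. Monotonicity of the coboundary comes from a nonlinearity estimate for return branches, proved in Sections 3–6.

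For tent maps, such partial sums give the invariant density [ITN]. A cone of monotone perturbations was used for period doubling by Eckmann and Epstein [EE]. Lemmas 1 and 2 adapt arguments of Singer [Si] and Guckenheimer [Gu].

We use two external results.

* Entropy is the exponential growth rate of lap numbers [MSz].
* A $C^3$ interval map with non-flat critical points, meaning of the local form $\text{const}\pm|\text{diffeomorphism}|^\ell$ with $\ell>1$, has no wandering intervals [MMS, SV]. Here $C^3$ is required only away from the critical points. Consequently, *if all cycles of $f_t$ are repelling, the preimages of $c$ are dense.* This is used only in Section 9.

## 2. Coordinates and nonlinearity

Put
$$k=\frac{\ell-1}2,\qquad s=\frac{\ell+1}2=k+1 .$$
Fix $t$ and use the coordinate $z=t-w$. Then $f_t$ becomes the convex map
$$F(z)=|\varphi(z)|^\ell,\qquad \varphi(z)=t^{1/\ell}\Phi(t-z),\qquad z\in I=[t-1,t].$$
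Its critical value is $0$, its image is $[0,t]$, and $F(t)=t$. With $B=t^{1/\ell}$, the substitution $z=x^\ell$ conjugates $F|_{[0,t]}$ to
$$T(x)=|\varphi(x^\ell)|,\qquad x\in[0,B].$$

We have $ST<0$ wherever $x>0$ and $Tx>0$. Recall the *minimum principle*: if $G$ is a diffeomorphism with $SG<0$, then $|G'|^{-1/2}$ is strictly convex.

All inverse branches below are compositions of $\varphi^{-1}$, $z\mapsto z^{1/\ell}$ and sign changes. They therefore have nonnegative Schwarzian derivative. For a diffeomorphism $h$ with $Sh\ge0$, define
$$N_h=-\frac{h''}{2k\,h'},\qquad \check h(u)=h(-u).$$
Then $N_{\check h}(u)=-N_h(-u)$, and
$$N_{h\circ\psi}=N_\psi+\psi'\cdot N_h\circ\psi,\qquad\quad N_\psi=N_h+\psi'/\psi\quad\text{if }\psi=h^{1/\ell}.\tag{2.1}$$
The condition $Sh\ge0$ says $N_h'\le-kN_h^2$. So $N_h$ is nonincreasing, and for $r>0$,
$$N_h(u_0)\le r\quad\Longrightarrow\quad N_h(u)\le\frac r{1+kr(u-u_0)}\quad\text{for }u\ge u_0.\tag{2.2}$$

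For $e>0$ define
$$\Delta_h(e)=eN_h(-e)-1,\qquad \rho_h(e)=\frac1s\Big(ke+\frac1{N_h(-e)}\Big),$$
with $\rho_h(e)=\infty$ if $N_h(-e)\le0$. By (2.2) and the definitions,
$$\rho_h\text{ is nonincreasing},\qquad\quad \Delta_h(e)\le0\iff\rho_h(e)\ge e.\tag{2.3}$$

The number $\Delta_h$ measures failure of convexity. Indeed, if $R\circ h=|\cdot|^\ell$ and $z=h(-u)$ with $u>0$, then differentiation gives
$$\frac{R(z)R''(z)}{R'(z)^2}=-\frac{2k}{\ell}\,\Delta_h(u).\tag{2.4}$$

**Definition.** A triple $(h,e,x_0)$ is *controlled* if $0\le x_0\le e$ and
$$\Delta_h(e)\le s\,\min\Big\{1-\frac{x_0}e,\ \frac{15}{16}\Big\}.$$

## 3. Gaps and branches

A point $x\in(0,B]$ is *minimal periodic* if it is periodic and $T^ix\ge x$ for all $i$. It is *minimal precritical* if, for some $q\geq 1$, we have $T^qx=0$ and $T^ix>x$ for $0<i<q$. A *base point* is a minimal precritical point or a repelling minimal periodic point.

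**Lemma 1.**

(a) Suppose $F'(t)>1$. Every nonrepelling cycle of $T$ that avoids $0$ contains a point $e_1$ such that all points of $(0,e_1)$ converge to the cycle without hitting $0$.

(b) If $\xi_0$ is a base point, then every minimal periodic point $e\ge\xi_0$ is repelling.

*Proof.* (a) Let $e$ lie on the cycle, let $p$ be its period, and put $G=T^{2p}$. Then $0<G'(e)\le1$. Consider the component containing $e$ of
$$\{x\in(0,B):T^ix>0\text{ for }1\le i\le2p\}.$$
By the minimum principle, $0<G'<1$ on one entire side $U$ of $e$ in this component. So all points of $U$ converge to $e$ under $G$ and never hit $0$.

The other endpoint of $U$ is not the fixed point $B$. Hence it is sent to $0$ by some $T^i$ with $0\le i\le2p$. Then $T^i(U)=(0,T^ie)$.

(b) If $F'(t)\le1$, convexity gives $F(z)\ge z$ on $I$ and $0\le F'\le1$ on $[0,t]$. Then there is no base point. So (a) applies. A nonrepelling minimal periodic point $e\ge\xi_0$ would satisfy $e>\xi_0$. By (a), $\xi_0$ would converge to the cycle of $e$ without hitting $0$. This is impossible for either kind of base point. ∎

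**A base point $\xi_0$ is fixed from here to the end of Section 6.**

A *gap of order $q$* is a component $E=(a,b)$ of the open set
$$\{x\in(0,B):\ T^qx<x,\ \text{ and }\ T^ix>x\text{ for }0<i<q\}.$$
At $b$, one of the defining inequalities becomes an equality. Thus $b$ is minimal periodic and $T^qb=b$. The same holds for $a$ if $a>0$.

On $E$ we have $T^q=|g|$, where
$$g(x)=\pm\varphi(F^{q-1}(x^\ell))$$
and the sign is chosen so that $g(b)=b$. The map $g$ is an increasing diffeomorphism on $(a,b]$, and on $[a,b]$ if $a>0$. Also $g'(b)\ge1$.

Call $E$ *admissible* if $b>\xi_0$, and *regular* if $a\ge\xi_0$.

**Lemma 2.** Let $E$ be admissible. Then $g$ has a zero $\xi\in E$, and $T^i>b$ on $E$ for $0<i<q$. If $E$ is regular, then $g(a)=-a$ and $g'>1$ on $[a,b]$. If $E$ is not regular, then $\xi=\xi_0$.

*Proof.* Suppose $E$ is regular. If $g(a)=a$, then $g(x)<x$ on $E$ gives $g'(a)\le1$, contrary to Lemma 1(b). So $g(a)=-a$. Both endpoints are repelling, and the minimum principle gives $g'>1$.

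If $E$ is not regular, it contains $\xi_0$. Then $\xi_0$ must be minimal precritical, and $g(\xi_0)=0$.

Let $0<i<q$. The point $T^i\xi$ exceeds $\xi$ and reaches $0$ in fewer than $q$ steps. So it is not in $E$, and $T^i\xi\ge b$. Moreover $T^ix\ne b$ for $x\in E$, since the orbit of $b$ never falls below $b$. Hence $T^i>b$ on $E$. ∎

Let $b$ be minimal periodic. A *$b$-branch of length $n$* is a diffeomorphism $h$ from $[-b,b]$ into $I$ such that
$$\varphi\circ F^{n-1}\circ h=\pm\mathrm{id},\qquad F^i(h(u))>b^\ell\quad\text{for }0<i<n,\ |u|<b.$$

Suppose $F^iz\ge b^\ell$ for $0<i<n$ and $F^nz<b^\ell$. Then $z\in h((-b,b))$ for a $b$-branch $h$ of length $n$. To see this, pull $(-b,b)$ back along the orbit of $z$. No intermediate pullback contains $b^\ell$, because the orbit of $b$ never falls below $b$.

The point $z$ determines $h$ up to the reflection $h\mapsto\check h$. Thus two $b$-branches either agree up to reflection or have disjoint open images.

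For an admissible gap $E$, let $h_E$ be the $b$-branch with $h_E(g(x))=x^\ell$ on $E$. It is increasing, has length $q$, and satisfies $h_E(b)=b^\ell$. Put
$$\psi=h_E^{1/\ell}\qquad\text{wherever }h_E\ge0 .$$
This extends $g^{-1}$.

**Lemma 3.** If $E$ is regular and $e\in[\xi_0,a)$ is minimal periodic, then $h_E(-\psi(e))\ge e^\ell$.

*Proof.* We first show that $h_E(-\psi(-x))>x^\ell$ for all $x\in[\xi_0,a)$. The map $P(x)=\psi(-\psi(-x))$ fixes $a$ and has $P'(a)<1$. So the inequality holds just to the left of $a$.

If it fails somewhere, let $x$ be the largest point of failure. Then $P(x)=x$ and $P'(x)\ge1$. The orbit of $x$ consists of $x$, the point $\psi(-x)\in E$, and points above $b$. Since $P$ is a local inverse of $T^{2q}$, the point $x$ is minimal periodic and nonrepelling. This contradicts Lemma 1(b).

Now suppose $h_E(-\psi(e))<e^\ell$. Then $e^\ell=h_E(-x_1)$ for some $x_1\in(\psi(-e),\psi(e))$. Hence $T^{2q}e=|g(x_1)|<e$, contradicting minimality. ∎

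**Lemma 4 (decomposition).** Let $z_0\in I$ and $n\ge2$, and put $x_i=(F^iz_0)^{1/\ell}$ for $i\ge1$. Suppose
$$x_*:=\min_{0<i<n}x_i>\max\{\xi_0,x_n\}.$$
Then $x_*$ lies in an admissible gap $E=(a,b)$, and $|g(x_*)|=x_n$. There are $j\ge0$ and a $b$-branch $h_0$ such that
$$z_0=h_0(\psi^j(x_*))=H(g(x_*)),\qquad H:=h_0\circ\psi^{j+1}.$$
Both $h_0$ and $h_E$ have length less than $n$, and $\varphi\circ F^{n-1}\circ H=\pm\mathrm{id}$.

*Proof.* The minimum is attained only once. Otherwise $x_*$ would be minimal periodic and could not map to $x_n<x_*$. Thus $x_*$ lies in a gap whose order $q$ is the remaining time to $n$.

Let $i\ge1$ be the first index with $x_i<b$. Then $x_i\in[x_*,b)\subset E$, and $z_0=h_0(x_i)$ for a $b$-branch $h_0$ of length $i$. By Lemma 2, the subsequent visits to $[0,b)$ occur at times $i+q,i+2q,\dots,n$. Those before time $n$ lie in $[x_*,b)$.

If $E$ is regular, a visit to $(a,\xi]$ is followed by a visit below $a$, which must occur at time $n$. If $E$ is not regular, all visits before time $n$ exceed $\xi=\xi_0$. In both cases $g>0$ at the visits before time $n-q$. So $x_i=\psi^j(x_*)$, where $n=i+(j+1)q$. ∎

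The map $H$ is defined on $[0,b]$, and on $[-a,b]$ when $E$ is regular.

## 4. The estimate at an orientation-reversing fixed point

**Lemma 5.** Let $E=(a,b)$ be regular and suppose $\Delta_{h_E}(b)\le0$. Let $h$ be a diffeomorphism on $[-a,b]$ with $Sh\ge0$ and $\Delta_h(a)\le0$. Put $H=h\circ\psi^m$, where $m\ge0$.

(i) If $0<e<a$ and $h_E(-\psi(e))\ge e^\ell$, then $\rho_H(a)\ge e$.

(ii) If $x_0\ge0$ and $x_0^\ell\le h_E(-\psi^m(a))$, then $(H,a,x_0)$ is controlled.

*Proof.* Rescale so that $a=1$. Then $\psi(-1)=1$, and $x_0\le1$ in (ii). Put
$$\varepsilon=\psi'(-1)\in(0,1),\qquad \eta=N_\psi(-1).$$
By (2.1), (2.2) and the hypothesis on $h_E$,
$$\eta\le\varepsilon+\frac1{1+s(b-1)}.\tag{4.1}$$
Define
$$\Gamma(x)=\eta+\frac{\varepsilon x}{1+2kx}.$$
By (2.1) and (2.2), a bound $N_{h\circ\psi^i}(-1)\le x$ with $x>0$ implies $N_{h\circ\psi^{i+1}}(-1)\le\Gamma(x)$.

If $\Gamma(1)\le1$, then $\Delta_H(1)\le0$ and both claims follow. So assume $\Gamma(1)>1$. Then $\eta>0$. Put $\nu=k\eta$.

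*Step 1: comparison with a Möbius map.* Integrating (2.2) for $\psi$ gives
$$\psi(u)\ge1+\frac{\varepsilon(u+1)}{1+\nu(u+1)}\qquad(-1\le u\le b).\tag{4.2}$$
To the left of $-1$ we have $N_\psi\ge\eta>0$, so $\psi$ is concave there. Wherever it is defined,
$$\psi(-u)\le1-\varepsilon(u-1)\qquad(u\ge1).\tag{4.3}$$

Let $d$ be the positive fixed point of
$$\Theta(x)=\frac{\varepsilon(2+x)}{1+\nu(2+x)},$$
and put $\theta=d/(2+d)$. Then
$$\theta+\nu d=\varepsilon,\qquad d=\frac{2\theta}{1-\theta},\qquad 1+\nu(2+d)=\frac\varepsilon\theta,\qquad 0<\theta<\varepsilon.\tag{4.4}$$
Since $\psi(b)=b$, (4.2) gives $\Theta(b-1)\le b-1$. Hence $b-1\ge d$.

*Step 2: a bound for $\Delta_H(1)$.* Put $r=\eta/(1-\theta)$. By (4.4), $1+2kr=\varepsilon/\theta$. Therefore
$$\Gamma(r)=r,\qquad \Gamma'(r)=\Theta'(d)=\omega:=\theta^2/\varepsilon<1 .$$
On $[0,\infty)$ the map $\Gamma$ is concave, with slope in $(0,1)$. So $r>1$, and
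$$\Delta_H(1)\le\Gamma^m(1)-1\le(1-\omega^m)(r-1).\tag{4.5}$$
By (4.1), $\eta(1+sd)\le1+\varepsilon+s\varepsilon d$. The left side equals
$$\eta(1+d)+\nu d=r(1+\theta)+\varepsilon-\theta .$$
Consequently
$$r-1\le\frac{s\varepsilon d}{1+\theta}=\frac{2s\varepsilon\theta}{1-\theta^2}.\tag{4.6}$$

*Step 3: proof of (i).* Define $\delta$ by $1/r=1-s\delta$. Then $\rho_H(1)\ge1-\delta$. Since $r-1\ge s\delta/(1-\delta)$, (4.6) gives
$$\frac1\delta\ge1+\frac{1-\theta^2}{2\varepsilon\theta}\ge\frac{1+\varepsilon\theta}{2\varepsilon\theta}.$$
By (4.4), $\nu=(\varepsilon-\theta)(1-\theta)/(2\theta)$. Using the two lower bounds for $1/\delta$ in the first and last steps respectively,
$$\frac{\varepsilon^2}\delta-\nu\ \ge\ \varepsilon^2+\frac{(1-\theta)(1+\varepsilon)}2\ \ge\ \frac{1+\varepsilon\theta}2\ \ge\ \frac1{2-\delta}.\tag{4.7}$$
The middle inequality is $(\varepsilon-\theta)(1+2\varepsilon)\ge0$.

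If $e>1-\delta$, then (4.2) and (4.7) give $\varepsilon(\psi(e)-1)>\delta$. By (4.3), $e\le\psi(-\psi(e))<1-\delta$, a contradiction. So $e\le1-\delta\le\rho_H(1)$.

*Step 4: proof of (ii).* The case $m=0$ is immediate, so let $m\ge1$. Put $d_m=\Theta^m(0)$. By (4.2), $\psi^m(1)\ge1+d_m$. Then (4.3) gives
$$\varepsilon d_m\le1-x_0\le1.\tag{4.8}$$
The other fixed point of $\Theta$ is $d_-=-2\varepsilon/(\nu d)$. The coordinate $(d-x)/(x-d_-)$ conjugates $\Theta$ to multiplication by $\omega$. Hence
$$(1-\omega^m)\,d=d_m\Big(1+\omega^m\frac{\nu d^2}{2\varepsilon}\Big)\le d_m(1+\theta\chi),\qquad \chi:=\frac{\theta^2(\varepsilon-\theta)}{\varepsilon^2(1-\theta)}<1 .$$
Together with (4.5), (4.6) and (4.8), this yields
$$\frac{\Delta_H(1)}s\le(1-x_0)\,\frac{1+\theta\chi}{1+\theta}\le1-x_0.\tag{4.9}$$

It remains to prove the bound $15/16$. If $\theta\le1/4$, then (4.5) and (4.6) give $\Delta_H(1)/s\le8/15$.

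Suppose $\theta>1/4$. By (4.4), $d_m\ge d_1\ge2\theta$. So (4.8) gives $2\theta^2\le1$. Since $\theta(\varepsilon-\theta)\le\varepsilon^2/4$, we get
$$\chi\le\frac{\theta}{4(1-\theta)}\le\frac58 .$$
Now (4.9) gives $\Delta_H(1)/s\le37/40<15/16$. ∎

## 5. Control of all branches

**Proposition 6.** Let $E=(a,b)$ be an admissible gap and $h$ a $b$-branch.

1. If $E$ is regular, then $\rho_h(b)\ge a$.
2. If $0\le x_0<b$ and $x_0^\ell\in h((-b,0))$, then $(h,b,x_0)$ is controlled.
3. If $h=h_E$ or $h=\check h_E$, then $\Delta_h(b)\le0$.

The next lemma is the inductive step. It is used again in Section 6.

**Lemma 7.** In the setting of Lemma 4, suppose that Proposition 6 holds for $h_0$, $h_E$ and their reflections.

(a) $\Delta_{\check H}(b)\le\max\{0,\Delta_{\check h_0}(b)\}$.

(b) If $E$ is regular, then $\rho_H(a)\ge e$ for every minimal periodic $e\in[\xi_0,a)$.

(c) Suppose $z_0=x_0^\ell$ with $0\le x_0<x_*$. If $g(x_*)>0$, then $(\check H,b,x_0)$ is controlled. If $g(x_*)<0$, then $E$ is regular and $(H,a,x_0)$ is controlled.

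*Proof.* (a) For $G=h\circ\psi$, formula (2.1) at the fixed point $b$ reads
$$\Delta_{\check G}(b)=\Delta_{\check h_E}(b)+\psi'(b)\,\Delta_{\check h}(b).$$
Here $\Delta_{\check h_E}(b)\le0$ and $0<\psi'(b)\le1$. Iterate, starting from $h=h_0$.

(b) We have $\rho_{h_0}(a)\ge\rho_{h_0}(b)\ge a$, so $\Delta_{h_0}(a)\le0$. Apply Lemmas 3 and 5(i).

(c) We have $z_0\in\check h_0((-b,0))$, so $(\check h_0,b,x_0)$ is controlled. The first assertion follows from (a).

Suppose $g(x_*)<0$. Then $\xi_0<x_*<\xi$, so $E$ is regular. There are three cases.

* Suppose $h_0\notin\{h_E,\check h_E\}$. The point $z_0<b^\ell$ lies outside $h_E((-b,b))=(h_E(-b),b^\ell)$. Thus $z_0\le h_E(-b)\le h_E(-\psi^{j+1}(a))$. Apply Lemma 5(ii) with $h=h_0$ and $m=j+1$.

* Suppose $h_0=h_E$. Then $x_0=\psi^{j+1}(x_*)>x_*$, contrary to the hypothesis.

* Suppose $h_0=\check h_E$. Put $h=\check h_E\circ\psi$ and $\varepsilon=\psi'(-a)\in(0,1)$. By (2.1) and (2.3),
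$$N_h(-a)=(1-\varepsilon)N_{h_E}(-a)+\varepsilon/a\le1/a .$$
Also $z_0=h_E(-\psi^j(x_*))\le h_E(-\psi^j(a))$. Apply Lemma 5(ii) with this $h$ and $m=j$. ∎

*Proof of Proposition 6.* We use induction on the length $n$ of $h$, for all admissible gaps simultaneously. All three claims hold whenever $\Delta_h(b)\le0$. For $n=1$, this inequality follows from (2.4) and the convexity of $F$.

Let $n\ge2$. Apply Lemma 4 to $z_0=h(u)$ with $u\in(-b,0)$. For claim 2, choose $u$ so that $z_0=x_0^\ell$. We obtain a gap $E_1=(a_1,b_1)$ containing $x_*>b$, and a map $H=h_0\circ\psi_1^{j+1}$.

No gap contains the minimal periodic point $b$. So $a_1\ge b$, and $E_1$ is regular. By induction, Lemma 7 applies to $E_1$. On $[-b,b]$ we have $h=\check H$ or $h=H$, since these are inverse branches along the same orbit.

*Case $h=\check H$.* Lemma 7(a) and claim 1 for $\check h_0$ give
$$\rho_h(b)\ge\rho_{\check H}(b_1)\ge\min\{b_1,\rho_{\check h_0}(b_1)\}\ge a_1\ge b .$$
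So $\Delta_h(b)\le0$.

*Case $h=H$ and $b<a_1$.* Lemma 7(b) with $e=b$ gives $\rho_h(b)\ge\rho_H(a_1)\ge b$. Again $\Delta_h(b)\le0$.

*Case $h=H$ and $b=a_1$.* Lemma 7(b) with $e=a$ gives claim 1. Lemma 7(c) gives claim 2.

For claim 3, suppose first that $h=h_E$. Then $b^\ell=H(b)$, so the orbit of $b=a_1$ passes through $\psi_1(a_1)\in E_1$. This is impossible: by Lemma 2, that orbit consists of $a_1$ and points $\ge b_1$. If $h=\check h_E$, let $x_0\uparrow b$ in claim 2 to get $\Delta_h(b)\le0$. ∎

## 6. A monotone coboundary

Fix $y\in[\xi_0^\ell,t]$ and put $A=y^{1/\ell}$. On $[0,y]$ define
$$v(z)=\ell z\Big(1-\frac ks\,\frac{z^{1/\ell}}A\Big).$$
Then
$$v'(z)=1+2k\Big(1-\frac{z^{1/\ell}}A\Big),\qquad z\le v(z)\le\ell z .$$

Let $R$ be the first return map of $F$ to $[0,y]$. Derivatives of $R$ at a point mean derivatives of the corresponding iterate of $F$. If $z$ returns and $Rz>0$, put
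$$D(z)=v'(z)-v'(Rz)+v(Rz)\frac{R''(z)}{R'(z)^2}.$$
This is the derivative of $v-(v\circ R)/R'$ along the branch.

Write $z=x_0^\ell$ and $Rz=u^\ell$ with $u>0$. Let $h$ be the inverse branch with $h(-u)=z$, and put $\tau=-\Delta_h(u)$. By (2.4),
$$D(z)=\frac{2k}A\,(Y-x_0),\qquad Y:=u+\tau\Big(A-\frac ksu\Big).\tag{6.1}$$

**Proposition 8.** We have $Y\ge\max\{x_0,A/32\}$. Hence $D\ge0$, and $D(z)\ge k/32$ for $z\le\sigma y$, where $\sigma=64^{-\ell}$.

*Proof.* We first find $e\ge u$ such that $h$ extends to $[-e,0]$, the triple $(h,e,x_0)$ is controlled, and
$$u+A\le2e .$$
If the return time is $1$, take $e=B$ and use the convexity of $F$. Otherwise apply Lemmas 4 and 7(c), noting that $x_*>A\ge\max\{x_0,u,\xi_0\}$.

* If $g(x_*)>0$, take $e=b$.
* If $g(x_*)<0$, take $e=a$. Here $g'>1$ gives $a-u\ge x_*-a$, so $u+A\le2a$.

Put $\Delta=\max\{0,\Delta_h(e)\}$. Define $\rho\le e$ by $s\rho-ke=e/(1+\Delta)$. Equivalently,
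$$(1+\Delta)(e-\rho)=e\Delta/s .$$
By (2.2),
$$\tau\ge\tau_0:=\frac{s(\rho-u)}{s\rho-ku}.$$
Since $A-ku/s>0$, it follows that
$$Y\ge u+\tau_0\Big(A-\frac ksu\Big)=\rho+\tau_0(A-\rho).$$

If $u\le\rho$, then $0\le\tau_0\le1$, so $Y\ge\min\{A,\rho\}$.

If $u>\rho$, then $(u-\rho)(A-\rho)\le(e-\rho)^2$, because $u+A\le2e$. Therefore
$$Y\ge\rho-\frac{s(e-\rho)^2}{s\rho-ke}=\rho-\Delta(e-\rho)=e\Big(1-\frac\Delta s\Big).$$

In both cases $Y\ge\min\{A,\,e(1-\Delta/s)\}$. Control gives $e(1-\Delta/s)\ge\max\{x_0,e/16\}$. Finally $x_0\le A\le2e$. ∎

Fix an integer $n_0\ge1$. Put $W(z)=v(Rz)/R'(z)$ if $z$ returns within $n_0$ steps and $Rz>0$. Put $W(z)=0$ otherwise. Define
$$X_y=v-W\qquad\text{on }[0,y].$$
In applications, $n_0$ is the length of the orbit under consideration.

**Proposition 9.** Suppose $A$ is not minimal periodic. Then $X_y$ is nondecreasing, $X_y'\ge k/32$ almost everywhere on $[0,\sigma y]$, and
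$$0<X_y(y)\le2\ell y .$$

*Proof.* The truncated return time is locally constant, except at the finitely many points that return exactly to $y$ within $n_0$ steps. Near a point with $Rz=0$, in terms of its inverse branch $h$,
$$W(h(u))=u\Big(1-\frac{k|u|}{sA}\Big)h'(u),$$
so $W$ is continuous there. Away from finitely many points, $X_y'$ equals $D$ or $v'$. Both are nonnegative, and both are at least $k/32$ on $[0,\sigma y]$.

*The value at $y$.* If $W(y)=0$, the bounds are clear. Otherwise $0<Ry<y$, so $A$ lies in an admissible gap.

If $g(A)>0$, then Lemma 2 shows that $R=F^q$ on all of $[\xi^\ell,y]$. Thus
$$0<v(\xi^\ell)=X_y(\xi^\ell)\le X_y(y)\le v(y).$$
If $g(A)=-u<0$, the gap is regular, and $-R'(y)=(u/A)^{\ell-1}g'(A)\ge(u/A)^{\ell-1}$. Hence
$$0<-W(y)\le\ell uA^{\ell-1}\le\ell y .$$
In both cases $0<X_y(y)\le2\ell y$.

*The jumps.* Suppose $Rz=F^iz=y$ with $i\le n_0$. Then $R'(z)\ne0$. On the side of $z$ where $F^i\le y$, the function $W$ tends to $W(z)=v(y)/R'(z)$. On the other side, the orbit misses $[0,y]$ at time $i$ and then follows the orbit of $y$. There $W$ tends to $W(y)/R'(z)$ or to $0$.

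Both $W(y)$ and $0$ are less than $v(y)$. The first side is the left one exactly when $R'(z)>0$. So $W$ always jumps downwards, and $X_y$ jumps upwards. ∎

By Lemma 1(b), the minimal periodic points $\ge\xi_0$ of any given period are isolated. So Proposition 9 excludes only countably many $y$.

## 7. Positive partial sums: Theorems B and C

Let $z_j$ be finitely many distinct points of $[0,t]$, carrying real weights $m_j$. List them in increasing order as $p_0<p_1<\cdots$, and put
$$M(y)=\sum_{z_j\le y}m_j .$$
Then
$$\sum_jm_j(t-z_j)=\int_0^tM(y)\,dy.\tag{7.1}$$
Let $p_i$ be the largest of the points that is $\le y$. For any function $X$, summation by parts gives
$$X(y)M(y)=\sum_{z_j\le y}m_jX(z_j)+\sum_{l<i}M(p_l)\big(X(p_{l+1})-X(p_l)\big)+M(p_i)\big(X(y)-X(p_i)\big).\tag{7.2}$$

Take $y=p_i$ and $X=X_{p_i}$, and use induction on $i$. This proves the following.

**Positivity principle.** Suppose $M(p_0)\ge0$. Suppose that, for every $i\ge1$, Proposition 9 applies at $y=p_i$ and $\sum_{z_j\le p_i}m_jX_{p_i}(z_j)\ge0$. Then $M\ge0$.

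Now let $z_j=F^jz_0$ and $m_j=1/DF^j(z_0)$ for $0\le j<n$. Suppose $z_0,z_n\in[0,y]$. The sum over successive returns telescopes:
$$\sum_{j<n,\ z_j\le y}m_jX_y(z_j)=v(z_0)-\frac{v(z_n)}{DF^n(z_0)}.\tag{7.3}$$
The last term is read as $0$ when $z_n=0$.

**Proposition 10.** Suppose $z_0\ge0$, that $z_j>z_0$ for $0<j<n$, and that $z_n=0$. With the weights $m_j=1/DF^j(z_0)$, we have $M>0$ on $[z_0,t]$. If $\zeta:=z_0>0$, then
$$\zeta+\int_0^tM\ \ge\ \tfrac14\,\zeta^{1-\gamma}\,t^\gamma,\tag{7.4}$$
where $\gamma>0$ depends only on $\ell$.

*Proof.* We have $M(p_0)=1$. The case $z_0=0$, $n=1$ is trivial. Otherwise take $\xi_0^\ell$ to be the smallest positive $z_j$. Then $\xi_0$ is minimal precritical.

Every $p_i$ eventually maps to $0$, so Proposition 9 applies at $y=p_i$ for $i\ge1$. The sum (7.3) equals $v(z_0)\ge0$. So $M\ge0$.

The right side of (7.2) at $y=p_i$ is in fact strictly positive. If $z_0>0$, this is because $v(z_0)>0$. If $z_0=0$, it is because $X_y(p_1)>X_y(0)$. Thus $M>0$ on $[z_0,t]$.

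Now let $\zeta>0$, and put $G(y)=\zeta+\int_0^yM$. For all but countably many $y\in[\zeta,t]$, (7.2) and Proposition 9 give
$$2\ell y\,M(y)\ \ge\ \zeta+\frac k{32}\int_0^{\sigma y}M\ \ge\ \min\{1,k/32\}\,G(\sigma y).$$
Divide by $2\ell y$ and integrate from $y_0/\sigma$ to $y_0/\sigma^2$, where $\zeta\le y_0\le\sigma^2t$. Since $G$ is nondecreasing, we obtain
$$G(y_0/\sigma^2)\ge(1+\kappa)\,G(y_0),\qquad \kappa:=\min\{1,k/32\}\log8<3 .$$
Iterating from $G(\zeta)=\zeta$ proves (7.4), with
$$\gamma=\frac{\log(1+\kappa)}{2\ell\log64}.\qquad∎$$

We now vary $t$, and write a dot for $d/dt$. Let $w_j=t-z_j$ be an orbit of $f_t$ depending smoothly on $t$. Since $f_t'(w_j)=F'(z_j)$,
$$t\dot w_{j+1}=w_{j+1}+F'(z_j)\,t\dot w_j.\tag{7.5}$$
Hence, whenever $DF^i(z_0)\ne0$,
$$\frac{t\,\dot w_i}{DF^i(z_0)}=t\dot w_0+\sum_{j=1}^i\frac{w_j}{DF^j(z_0)}.\tag{7.6}$$

**Proof of Theorem B.** Let $w_0=w$, and let $n$ be minimal with $w_{n-1}=c$. Then $z_0,\dots,z_{n-1}$ are positive and distinct, and $z_n=0$.

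By the implicit function theorem, this orbit continues smoothly in $t$, with $w_{n-1}=c$. The continuation can end inside $(0,1]$ only if the smallest of $z_0,\dots,z_{n-1}$ approaches $0$. Call this smallest point $\zeta(t)$. Its index is constant, because the points stay distinct. At the initial parameter, $\zeta\le t-w$.

Apply (7.6) and (7.1) to the part of the orbit starting at $\zeta$. Its first point is $t-\zeta$ and its last point is the constant $c$. This gives
$$t\dot\zeta=\zeta+\int_0^tM .$$
By (7.4),
$$\frac d{dt}\,\zeta^\gamma\ \ge\ \frac14\,\frac d{dt}\,t^\gamma>0.\tag{7.7}$$

Decrease $t$. Along the continuation $t-c=z_{n-1}>0$, so the continuation ends at some $t_*\ge c$, where $\zeta\to0$. In the limit, the critical value $0$ of $F$ is periodic. So $t_*$ is superstable. Integrating (7.7) gives
$$t^\gamma-t_*^\gamma\le4\zeta(t)^\gamma\le4(t-w)^\gamma.\qquad∎$$

**Proof of Theorem C.** Take $w_0=t$, so that $z_0=0$. By (7.6), (7.1) and Proposition 10,
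$$\frac{\partial_tf_t^n(c)}{Df_t^{\,n-1}(f_t(c))}=\frac1t\int_0^tM>0 .$$

Encode the kneading sequence as $K(t)=(\epsilon_i(t))_{i\ge1}$, where
$$\epsilon_i(t)=\operatorname{sgn}Df_t^i(f_t(c))\in\{-1,0,1\},$$
and order sequences lexicographically. Consider a finite truncation of $K$. It is locally constant near any parameter where it has no zero entry.

If its first zero at $t_0$ has index $n$, then $c$ has minimal period $n$. The earlier entries are constant near $t_0$. By the inequality just proved, $\epsilon_n$ takes the values $1,0,-1$ as $t$ increases through $t_0$.

So every truncation is nonincreasing, and hence so is $K$. Moreover, $K$ changes strictly on both sides of every superstable parameter.

Finally, (7.7) shows that every preimage of $c$ in $(0,t)$ continues to all larger parameters. Distinct preimages remain distinct. So the lap number of $f_t^n$ on $[0,t]=f_t([0,1])$ is nondecreasing in $t$. By [MSz], so is the entropy. ∎

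## 8. Multipliers: Theorem D

Let $z_0,\dots,z_{q-1}$ be the cycle, with $z_0=p_0$ its smallest point. Indices are taken modulo $q$. Since $\lambda\ne0$, we have $p_0>0$.

*Step 1: there is a base point with $\xi_0^\ell\le p_i$ for all $i\ge1$, and $(F^q)''(p_0)\ge0$.*

If $\lambda>1$, take $\xi_0=p_0^{1/\ell}$. Apply Proposition 8 with $y=p_0$ and $x_0=u=A$. It gives $\tau\ge0$, which is the required inequality by (2.4).

If $\lambda<0$, then $a=p_0^{1/\ell}$ is the left endpoint of a gap $E=(a,b)$ of order $q$. The function $|g|$ decreases near $a$, so $g(a)=-a$. The zero $\xi$ of $g$ is minimal precritical. Take $\xi_0=\xi$. By Lemma 2, the other points of the cycle are at least $b^\ell$. Proposition 6(3) and (2.3) give $\Delta_{h_E}(a)\le0$. Again (2.4) applies.

*Step 2: a linear functional.* Since $\lambda\ne1$, for every function $Z$ on the cycle there is a unique periodic solution $V$ of
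$$V_j-\frac{V_{j+1}}{F'(z_j)}=Z(z_j).$$
Define
$$\Psi(Z)=\sum_jV_{j+1}\frac{F''(z_j)}{F'(z_j)^2}.$$
This is linear in $Z$, so $\Psi(Z)=\sum_jm_jZ(z_j)$ for certain weights $m_j$. We apply the positivity principle to these weights.

Let $Z$ be the indicator of $p_0$. Then $V_0=(1-1/\lambda)^{-1}>0$, and the chain rule gives
$$M(p_0)=V_0\,\frac{(F^q)''(p_0)}{\lambda^2}\ge0 .$$

Next let $y=p_i$ with $i\ge1$. This point is not minimal in its cycle, so Proposition 9 applies. Take $Z=X_y\mathbf 1_{[0,y]}$. The solution has $V_j=v(z_j)$ for $z_j\le y$, and $V_j=V_{j+1}/F'(z_j)$ otherwise. By the chain rule,
$$\Psi(Z)=\sum_{z_j\le y}v(Rz_j)\frac{R''(z_j)}{R'(z_j)^2}=\sum_{z_j\le y}D(z_j)\ge0 .$$
The terms involving $v'$ cancel because $R$ permutes these points. Hence $M\ge0$.

*Step 3: the derivative of the multiplier.* Continue the cycle in $t$, and put $V_j=w_j-t\dot w_j$. By (7.5), $t\dot w_j=-V_{j+1}/F'(z_j)$. So $V$ is the solution for $Z(z)=t-z$. Since $f_t''(w_j)=-F''(z_j)$,
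$$t\frac d{dt}\log|\lambda|=q+\sum_j\frac{f_t''(w_j)}{f_t'(w_j)}\,t\dot w_j=q+\Psi(Z)=q+\int_0^tM\ \ge\ q.\qquad∎$$

## 9. Density and rigidity: Theorem A

**Lemma 11.** The set of parameters with a neutral cycle has Lebesgue measure zero.

*Proof.* By Theorem D, the pairs $(t,w)$ where $w$ has minimal period $q$ and multiplier $-1$ are isolated. So there are only countably many. The fixed point $w=0$ is neutral for at most one parameter.

Consider any other cycle, of minimal period $q$ and multiplier $1$. Let $z_0=p_0<t$ be its smallest point, and use the weights $m_j=1/DF^j(z_0)$ for $0\le j<q$. We claim that $M\ge0$. This is clear if $q=1$.

Let $q\ge2$. The map $F^q$ fixes $p_0$ and $p_1$, with derivative $1$ at both. If it had no critical point between them, the minimum principle would give $DF^q>1$ on $(p_0,p_1)$, which is impossible. So some point of $(p_0,p_1)$ eventually maps to $0$. The smallest point of its orbit before it reaches $0$ provides a base point with $\xi_0^\ell<p_1$.

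The sums (7.3) vanish, because the multiplier is $1$. The positivity principle gives $M\ge0$.

Since $M=1$ just to the right of $p_0$, (7.6) and (7.1) give, with $w_0$ held fixed,
$$\partial_tf_t^q(w_0)=\frac1t\int_0^tM>0 .$$
So near this point the solutions of $f_t^q(w)=w$ form a $C^1$ graph $t=t(w)$. On this graph, $Df_t^q(w)=1$ exactly where $t'(w)=0$. By Sard's theorem, the corresponding parameters form a null set. Countably many such graphs cover all these cycles. ∎

**Proof of Theorem A.** Openness follows from the implicit function theorem.

By Lemma 11, every open parameter interval $U$ contains a parameter $t$ with no neutral cycle. Either $t$ is hyperbolic, or all cycles of $f_t$ are repelling. In the second case the preimages of $c$ are dense, so they accumulate on the critical value $t$ from below. By Theorem B, superstable parameters accumulate on $t$. In both cases $U$ contains a hyperbolic parameter.

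For rigidity, suppose all cycles of $f_t$ are repelling and another parameter has the same kneading sequence. By Theorem C, $K$ is constant on the interval between them. This interval contains no superstable parameter, because $K$ changes strictly at those. By density, it contains a hyperbolic parameter $t_1$.

The itinerary of the critical value of $f_{t_1}$ is periodic. This is clear if $t_1<c$. If $t_1>c$, convexity gives $F'(t_1)\ge t_1/c>1$. Then Lemma 1(a) shows that the critical value has the same itinerary as a point of the attracting cycle.

Thus the itinerary of $f_t(c)$ is periodic, say with period $q$, and never visits $c$. The points $f_t(c)$ and $f_t^{q+1}(c)$ have the same itinerary. They coincide, because the preimages of $c$ are dense. Hence $f_t^q(c)=c$, a contradiction. ∎

## References

[BK] Z. Buczolich, G. Keszthelyi, *Isentropes and Lyapunov exponents*, arXiv:1804.01837.

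[BR] M. Benedicks, A. Rodrigues, *Topological entropy for power-law unimodal maps*, arXiv:2605.12238.

[EE] J.-P. Eckmann, H. Epstein, *Bounds on the unstable eigenvalue for period doubling*, Comm. Math. Phys. 128 (1990).

[GS] J. Graczyk, G. Świątek, *Generic hyperbolicity in the logistic family*, Ann. of Math. 146 (1997).

[Gu] J. Guckenheimer, *Sensitive dependence to initial conditions for one dimensional maps*, Comm. Math. Phys. 70 (1979).

[ITN] S. Ito, S. Tanaka, H. Nakada, *On unimodal linear transformations and chaos I, II*, Tokyo J. Math. 2 (1979).

[KSS] O. Kozlovski, W. Shen, S. van Strien, *Rigidity for real polynomials*, Ann. of Math. 165 (2007); *Density of hyperbolicity in dimension one*, Ann. of Math. 166 (2007).

[LSS] G. Levin, W. Shen, S. van Strien, *Positive transversality via transfer operators and holomorphic motions with applications to monotonicity for interval maps*, arXiv:1902.06732.

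[Ly] M. Lyubich, *Dynamics of quadratic polynomials I, II*, Acta Math. 178 (1997).

[MMS] M. Martens, W. de Melo, S. van Strien, *Julia–Fatou–Sullivan theory for real one-dimensional dynamics*, Acta Math. 168 (1992).

[MS] W. de Melo, S. van Strien, *One-Dimensional Dynamics*, Springer, 1993.

[MSz] M. Misiurewicz, W. Szlenk, *Entropy of piecewise monotone mappings*, Studia Math. 67 (1980).

[MT] J. Milnor, W. Thurston, *On iterated maps of the interval*, Lecture Notes in Math. 1342, Springer, 1988.

[MV] M. Misiurewicz, E. Visinescu, *Kneading sequences of skew tent maps*, Ann. Inst. H. Poincaré Probab. Statist. 27 (1991).

[RS] L. Rempe-Gillen, S. van Strien, *Density of hyperbolicity for classes of real transcendental entire functions and circle maps*, Duke Math. J. 164 (2015).

[Si] D. Singer, *Stable orbits and bifurcation of maps of the interval*, SIAM J. Appl. Math. 35 (1978).

[SV] S. van Strien, E. Vargas, *Real bounds, ergodicity and negative Schwarzian for multimodal maps*, J. Amer. Math. Soc. 17 (2004).

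[Ts] M. Tsujii, *A simple proof for monotonicity of entropy in the quadratic family*, Ergodic Theory Dynam. Systems 20 (2000).
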